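# A quintic Erdős–Pósa bound for directed cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reed, Robertson, Seymour, and Thomas [Combinatorica 1996] proved Younger's conjecture: there is a function $f$ such that every digraph has $k$ vertex-disjoint directed cycles or a feedback vertex set of size at most $f(k)$. Their bound is not elementary. The only polynomial bound known, due to Campos, Ibiapina, Lopes, Nogueira, and Sau [arXiv 2026], comes from the Directed Grid Theorem and has degree $20\,031\,569$. We prove that $f(k)=k^5\log^{O(1)}k$ suffices. This also improves the bound $O(k^6)$ known for half-integral packings. The proof does not use the Directed Grid Theorem. It gives a polynomial-time algorithm that approximates the maximum number of vertex-disjoint directed cycles within a factor $n^{4/9}\log^{O(1)}n$, improving on the factor $O(\sqrt n)$.

**Keywords:** digraphs, Erdős–Pósa property, Younger's conjecture, feedback vertex set, cycle packing.

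## 1 Introduction

**Cycles in undirected graphs.** Erdős and Pósa [6] showed that a graph without $k$ disjoint cycles has a set of $O(k\log k)$ vertices meeting every cycle, and that this order of growth is optimal.

**Cycles in directed graphs.** For a digraph $D$, let $\nu(D)$ be the maximum number of vertex-disjoint directed cycles. Let $\tau(D)$ be the minimum size of a *feedback vertex set*, a set meeting every directed cycle. Younger [27] conjectured in 1973 that $\tau$ is bounded by a function of $\nu$. Reed, Robertson, Seymour, and Thomas [23] proved this with a non-elementary function, and Hatzel, Kreutzer, Milani, and Muzi [13] obtained a tower of exponentials of fixed height. The undirected lower bound $\Omega(k\log k)$ also holds for digraphs (see [23]).

Much better bounds are known when the cycles may overlap. Seymour [25] proved a nearly linear bound for fractional packings. Masařík, Muzi, Pilipczuk, Rzążewski, and Sorge [19] proved the bound $O(k^4)$ when each vertex may lie on four cycles, and $O(k^6)$ when it may lie on two. For arc-disjoint cycles in Eulerian digraphs, Galby, Sharma, and van der Steenhoven [10] proved the bound $O(k^4)$.

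Our starting point is the work of Campos, Lopes, Nogueira, and Sau [3]. Improving on [20], they showed that polynomial directed treewidth forces a large bramble with congestion two, and deduced half-integral packings from it. They singled out integral packings as a much harder problem, because of the connection with Younger's conjecture. Shortly afterwards, together with Ibiapina [2], they announced a Directed Grid Theorem with a polynomial bound of degree $20\,031\,568$, which gives $\tau=O(\nu^{20\,031\,569})$. They state that they have not yet checked the whole proof in detail, and they name a human-friendly proof as a goal. We use none of its results.

**Our contribution.** We reduce the degree for Younger's conjecture to five.

**Theorem 1.1.** *There is a constant $c$ such that, for every $k\ge2$, every digraph has $k$ vertex-disjoint directed cycles or a feedback vertex set of size $O(k^5\log^ck)$.*

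We make no attempt to optimize $c$.

**Applications.** Applied to line digraphs, Theorem 1.1 gives the same bound for arc-disjoint cycles and feedback arc sets. Its proof also yields the following.

**Theorem 1.2.** *There is a polynomial-time algorithm that, given an $n$-vertex digraph $D$, finds at least $\nu(D)^{1/5}/\log^{O(1)}n$ vertex-disjoint directed cycles. Moreover, the maximum number of vertex-disjoint directed cycles can be approximated in polynomial time within a factor $n^{4/9}\log^{O(1)}n$.*

To our knowledge, the best previous factor was $O(\sqrt n)$, from the work of Krivelevich, Nutov, Salavatipour, Verstraete, and Yuster [16]. Grohe and Grüber [12] showed how to find $g(\nu(D))$ disjoint cycles in polynomial time, for an unbounded but very slowly growing function $g$.

**Further research.** We do not expect the exponent five to be optimal, and we leave open whether $\tau\le\nu^{1+o(1)}$. We also obtain no new bound for the Directed Grid Theorem. Our arguments run inside the acyclic digraph left by a small feedback vertex set, and such a set is not available in that setting.

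**Organization.** Section 2 outlines the proof and its relation to earlier work, and Section 3 collects notation and tools. Section 4 finds local routing structures in dense families of paths. Section 5 connects such structures in series, and Section 6 closes them into cycles. Section 7 proves Theorems 1.1 and 1.2.

## 2 Proof overview

In this section we ignore polylogarithmic factors. A minimal counterexample has a feedback vertex set $X$ of size $k^5$ and a family of $k^5$ cycles with small congestion. As in [24, 20, 3], we look at the intersection graph of this family. If it is sparse, then $k$ of the cycles are disjoint. Otherwise $D-X$ is an acyclic digraph containing $k^5$ paths, each of which meets $k^4$ others on average.

**Combs and monotone cores.** Average degree $k^3$ already forces one of two structures. A *comb* consists of $k$ disjoint paths and a root that can reach any one of them while avoiding the others. A *monotone core* has $k^2$ inputs and outputs and links them in an order-preserving way. This is an acyclic counterpart of the alternative between many leaves and a long bare path used by Leaf and Seymour [17]. Its last step is in the spirit of Thomassen's theorem on two disjoint paths [26]. The new difficulty is that the paths from the root must respect the topological order. We handle it by a sweep in which certain paths act as *gates*.

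**Chains.** Next we connect $k$ combs in series. Such *chains* play the role of the path-of-sets systems of [4] and the paths of well-linked sets of [13, 2]. We find them with a random walk that moves forward along the paths and switches between them. An entropy argument, which we borrow from Benjamini, Duminil-Copin, Kozma, and Yadin [1], shows that nearby starting points have almost the same future and past. A chain of $k$ combs contains a *router*, which realizes every matching between $k$ inputs and $k$ outputs. A second application of the same lemma gives a short chain of routers or of monotone cores.

**Closing the cycles.** There are many ways back from the end of this chain to its beginning that pass through $X$ only a few times. Hence many of them jump backward over one member of the chain. Backward jumps are also used in [14, 13], but here acyclicity forces them to exist. A router closed by $k$ paths gives $k$ cycles. So does a monotone core closed by $k^2$ paths, by the Erdős–Szekeres theorem, as in [23].

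## 3 Preliminaries

### 3.1 Paths and flows

Paths, walks, and cycles are directed, and *disjoint* means vertex-disjoint. Logarithms are binary. Families may have repeated members. The *congestion* of a family is the largest number of members containing one vertex. A family of $n\ge1$ paths is *$\delta$-dense* if at least $\delta n$ unordered pairs of its members intersect. In that case $n\ge2\delta$.

An *$A$–$A'$ path* is any path that starts in $A$ and ends in $A'$. A *flow* assigns nonnegative weights to walks. Its *value* is the total weight, and the *load* of a vertex is the total weight of the walks containing it. We use two standard consequences of the theory of maximum flows.

**(F1)** If a flow from $A$ to $A'$ has value $r$ and all loads are at most $\kappa$, then the union of its walks contains at least $r/\kappa$ disjoint $A$–$A'$ paths. If $A'$ is partitioned into two sets that each receive $\kappa t$ units, for an integer $t$, then we can choose $2t$ such paths with $t$ ending in each set.

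**(F2)** If a family of $j$ disjoint $A$–$A'$ paths is not of maximum size, then there is a family of $j+1$ disjoint $A$–$A'$ paths whose first and last vertices include those of the given family.

### 3.2 Known results

Let $\nu^*(D)$ be the maximum total weight that can be put on cycles so that every vertex has load at most one.

**Proposition 3.1** ([25, 8, 21]). *Given a digraph $D$ with $n\ge2$ vertices, one can find in polynomial time a feedback vertex set of size $O(\nu^*(D)\log^2n)$ and a family of $\lceil\nu^*(D)\rceil$ cycles with congestion $O(\log n)$.*

The first part is a weak form of Seymour's theorem, made algorithmic in [8]. The second is derandomized rounding of an optimal fractional packing.

**Proposition 3.2** (Region growing [18, 11]). *Let $d$ be a pseudometric on $m\ge2$ points, let $(x,y)$ be a random pair of points, and let $\varepsilon>0$. One can find in polynomial time a partition into sets of diameter at most $\varepsilon$ that separates $x$ from $y$ with probability $O(\varepsilon^{-1}\log m)\cdot\mathbb E\,d(x,y)$.*

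**Proposition 3.3** (Cut-matching game [15]). *Let $Y$ be a set of even size. Suppose that for every partition of $Y$ into two halves we are given a perfect matching between the halves. Then there are $O(\log^2|Y|)$ partitions such that, in the multigraph formed by their matchings, at least $|S|/2$ edges leave every set $S$ with $|S|\le|Y|/2$.*

### 3.3 Blocks in acyclic digraphs

In Sections 4–6, $\lambda$ is an integer larger than a suitable absolute constant $\lambda_0$, and
$$\kappa=\lambda^{16}.$$
It will eventually be polylogarithmic in $\tau(D)$. In Sections 4 and 5 we work in an acyclic digraph $H$ with a fixed topological order, to which "before" and "after" refer. An *interval* is a set of consecutive vertices.

Let $\mathcal P$ be a family of paths and $I$ an interval. A vertex of $I$ is an *entry* if its predecessor on some path of $\mathcal P$ lies before $I$. It is an *exit* if its successor on some path of $\mathcal P$ lies after $I$. Distinct entries are witnessed by distinct paths, and so are distinct exits.

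**Definition 3.4** (Blocks). A *block* for $\mathcal P$ consists of an interval $I$, a subgraph of $H[I]$, and two nonempty sets of *terminals* in this subgraph: a set $\mathrm{In}$ of entries and a set $\mathrm{Out}$ of exits. Each of the two sets carries nonnegative *weights* of total one. The weights are uniform unless stated otherwise.

A *refinement* of $\mathcal P$ is a family of subpaths of members of $\mathcal P$ in which the subpaths taken from one member are disjoint. Its congestion is at most that of $\mathcal P$, and each of its blocks is a block for $\mathcal P$.

## 4 Combs and cores

**Definition 4.1** (Combs). An *out-comb* of order $M$ consists of $M$ disjoint paths, called *strands*, a *root* vertex on none of them, and a *tooth* for each strand. A tooth is a path from the root to that strand which meets the strands only in its last vertex. The set $\mathrm{In}$ consists of the root, with weight $1/2$, and the first vertices of the strands, with weight $1/(2M)$ each. The set $\mathrm{Out}$ consists of the last vertices of the strands. An *in-comb* is defined by reversing all directions.

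**Definition 4.2** (Cores). A *core* of order $s$ consists of

- disjoint sets $\mathrm{In}$ and $\mathrm{Out}$ of $s$ terminals each, and a set of $s$ *labels*;
- pairwise disjoint vertex sets $S_x\ni x$, one for each terminal $x$;
- pairwise disjoint vertex sets $Q_c$, one for each label $c$;
- for all $a\in\mathrm{In}$, $b\in\mathrm{Out}$, and each label $c$, an $a$–$b$ path inside $S_a\cup Q_c\cup S_b$, called a *route*.

The core is a *router* if all sets $Q_c$ are empty. It is *monotone* if $\mathrm{In}$ and $\mathrm{Out}$ have linear orders that are preserved by any two disjoint $\mathrm{In}$–$\mathrm{Out}$ paths in the union of the routes.

Routes with pairwise distinct terminals and labels have congestion at most two, and in a router they are disjoint. Deleting equally many in-terminals, out-terminals, and labels leaves a core of the same kind.

**Lemma 4.3.** *Let $M,s\ge1$ and $W=64Ms$. Let $R_0,\dots,R_W$ be disjoint paths of $H$, called rows. Let $C_1,\dots,C_W$ be disjoint paths, called columns, where $C_i$ starts on $R_0$ and ends on $R_i$. Then their union contains an out-comb of order $M$ or a monotone core of order $s$. In both cases, the in-terminals are first vertices of rows and the out-terminals are last vertices of rows.*

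*Proof.* A *jump* is a subpath of a column between two consecutive vertices that lie on rows. Put $d=4s$.

**The sweep.** We scan the vertices in topological order, and build a rooted tree on the rows. Initially only $R_0$ is *active*, and it is the root. When a column that has not been stopped reaches an inactive row, we *activate* the row at that vertex. Its parent is the row on which the last jump of that column started.

A row whose depth is a positive multiple of $d$ is a *gate*. The first $s$ columns that reach a gate are *stopped* at their first vertex on it, and their remaining parts are deleted. From now on, columns and jumps refer to what is left.

A gate *opens* at the vertex where the $s$-th column is stopped, if there is one. The row $R_0$ opens at its first vertex, and every other active row opens where it is activated. By construction,

$(*)$ every jump starts on its row at or after the vertex where that row opens.

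So one can reach any active row from the first vertex of $R_0$, using only its ancestors and their activating jumps. If the tree has at least $M$ leaves, then $M$ of them are the strands of an out-comb. Assume that it has fewer.

**Counting gates.** The *lane* of a gate consists of its $d-1$ nearest proper ancestors. The gate is *clean* if every row of its lane has exactly one child. Clean gates have disjoint lanes, so there are at most $W/d$ of them. An unclean gate is determined by the lowest branching row of its lane together with one child of that row. Hence there are fewer than $2M$ unclean gates.

It follows that at most $s(W/d+2M)\le W/2$ columns are stopped. So at least $W/2$ rows other than $R_0$ are active. Each of them is at most $d-1$ steps above a gate or a leaf. Thus there are at least $W/(2d)-M=7M$ gates, and at least $4M$ of them are clean and are not leaves. Call these gates *useful*. Every useful gate opens.

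**One useful gate.** Let $x_d$ be a useful gate, with lane $x_1,\dots,x_{d-1}$ in order of increasing depth. Consider the $s$ columns stopped at $x_d$. A jump of one of them is *irregular* if it lands on some $x_i$ with $2\le i\le d$ and starts on a row outside $\{x_{i-1},\dots,x_{d-1}\}$. We shall assign a strand to the gate or find a monotone core.

*Case A: there is an irregular jump.* Choose one with $i$ maximum. Let it belong to the column $C$ and start on the row $y$. We assign the strand $x_{i-1}$ to the gate.

From the end of this jump we can reach the last vertex of $C$ while meeting no row except $x_i,\dots,x_d$. This is trivial if $i=d$. Otherwise, by maximality of $i$, the last vertex of $C$ on a row outside $\{x_{i+1},\dots,x_d\}$ lies on $x_i$. We follow $x_i$ to this vertex and then follow $C$.

If $y$ belongs to the lane of another useful gate, we say that $x_d$ *depends* on that gate.

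*Case B: there is no irregular jump.* Then each of the $s$ columns has a final subpath that starts on $x_1$ and afterwards meets no row except $x_2,\dots,x_d$. Call these subpaths $Q_1,\dots,Q_s$. Each of their jumps increases the row index by at most one. Let $F$ be the union of $Q_1,\dots,Q_s$ and $x_2,\dots,x_{d-1}$.

Suppose first that $F$ contains two disjoint paths, one from $x_1$ to $x_d$, and one from the first vertex of a row in $\{x_2,\dots,x_{d-1}\}$ to the last vertex of such a row. We call the former a *bypass* and assign the latter as the strand of the gate. The strand meets some $Q_c$, so it can be reached from $x_1$ inside $F$. It uses only jumps with both ends on $x_2,\dots,x_{d-1}$.

Suppose now that there are no such paths. Let $\mathrm{In}$ consist of the first vertices of $x_2,\dots,x_{s+1}$, and $\mathrm{Out}$ of the last vertices of $x_{s+2},\dots,x_{2s+1}$. Each $Q_c$ visits the rows for the first time in increasing order. So these rows and $Q_1,\dots,Q_s$ define a core of order $s$. We claim that it is monotone.

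Otherwise $F$ has disjoint $\mathrm{In}$–$\mathrm{Out}$ paths $P$ from $x_a$ to $x_{a'}$ and $P'$ from $x_b$ to $x_{b'}$, with $a<b<b'<a'$. Call a vertex *marked* if it lies on some $Q_c$. Let $u$ be the first marked vertex of $x_a$, and $v$ the last marked vertex of $x_{a'}$. Both lie on $P$.

Every $Q_c$ meets $x_a$ before its first visit to $x_b$, and meets $x_{a'}$ after its last visit to $x_{b'}$. Hence all marked vertices of $P'$ lie strictly between $u$ and $v$ in the topological order. Follow the path $Q_c$ through $u$ up to $u$, then $P$ up to $v$, and then the path $Q_{c'}$ through $v$. This is a path from $x_1$ to $x_d$ that avoids $P'$, a contradiction.

**Assembling the comb.** We may now assume that every useful gate has a strand. Each gate depends on at most one other, so the undirected dependency graph is $3$-colorable. We can therefore *select* $M$ useful gates with no dependencies among them. Their strands are disjoint.

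Call an active row *free* if it is not in the lane of a selected gate. We claim that the opening vertex of every free row, when it exists, can be reached from the first vertex of $R_0$ while avoiding the strands. We use induction on the position of this vertex in the topological order. The claim is trivial for $R_0$.

If the row is neither $R_0$ nor a selected gate, its parent is free. The claim follows from $(*)$ and the activating jump.

Let the row be a selected gate $x_d$. The parent of $x_1$ is free and opens earlier.

- In Case A we can reach $x_1,\dots,x_{i-2}$ at their opening vertices. The row $y$ is one of these rows, or it is free and opens before $x_d$ does. By $(*)$ we can take the irregular jump and continue to $x_d$, avoiding $x_{i-1}$.
- In Case B we reach $x_1$ at its opening vertex and take the bypass.

In both cases we arrive at a vertex where a column was stopped, which is at or before the opening vertex of $x_d$. None of the jumps used lies on a strand, because distinct jumps are internally disjoint. This proves the claim.

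In particular, we can reach the parent of each selected lane. From there we obtain a tooth, through $x_1,\dots,x_{i-2}$ in Case A and through $x_1$ and $F$ in Case B. ∎

To apply Lemma 4.3 we need rows that run through a whole interval. The next lemma finds them.

**Lemma 4.4.** *Let $\mathcal P$ be a $\lambda^4Ms$-dense family of $n\le2^\lambda$ paths with congestion at most $\lambda$. Then $\mathcal P$ has a block that is an out-comb of order $M$, an in-comb of order $M$, or a monotone core of order $s$.*

*Proof.* Put $W=64Ms$ and $u=2\lambda^2W$. A path *spans* an interval if it has a vertex before it and a vertex after it.

**Choosing the interval.** Choose a common vertex for each intersecting pair. Discard the at most $2\lambda n$ pairs whose vertex is an end of one of the two paths. Build a balanced binary tree over the chosen vertices, in topological order. It has at most $3\lambda$ levels, and each node corresponds to the smallest interval containing its leaves.

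Assign each pair to the highest ancestor of its vertex that one of its two paths spans. Neither path spans the parent of that node, if there is one. On each level, a path spans all but at most two of the intervals that it meets. So each path takes part in pairs at no more than $12\lambda$ nodes.

Since $\lambda^4Ms-2\lambda\ge144\lambda u$, there is a node $I$ whose pairs involve $n'\ge1$ paths and number at least $12un'$. Restrict these paths to $I$. Call them *long* if they span $I$, and *short* otherwise. Every pair assigned to $I$ contains a long path.

**Choosing the root.** We claim that, possibly after reversing all directions, there are

- an initial subpath $R_0$ of a long path;
- distinct long paths $P_1,\dots,P_u$ that avoid $R_0$;
- distinct paths $P'_1,\dots,P'_u$ of the family, where $P'_i$ has a subpath from $R_0$ to $P_i$.

Start with the set $\mathcal S$ of all long paths, and repeat the following while it is nonempty.

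Suppose that every path of $\mathcal S$ meets at least $5u$ others in $\mathcal S$. Let $v$ be the first vertex by which some $P\in\mathcal S$ has met $u$ others in $\mathcal S$. By then, each path of $\mathcal S$ has met fewer than $u+\lambda\le2u$ others in $\mathcal S$. Let $R_0$ be $P$ up to $v$, and take $u$ other paths of $\mathcal S$ that meet it. Each of them meets more than $3u$ paths of $\mathcal S$ only after $v$, and at least $u$ of those avoid $R_0$. We choose the paths $P_i$ greedily and stop.

Otherwise some $P\in\mathcal S$ meets fewer than $5u$ others in $\mathcal S$. Call a short path *heavy* if it meets at least $12u$ paths of $\mathcal S$. Suppose that $P$ meets $2u$ heavy paths, and cut each of them at a vertex of $P$. One of the two parts meets $6u$ paths of $\mathcal S$, and at least $u$ of those avoid $P$. After possibly reversing directions, this is the final part for $u$ of the heavy paths. We take $R_0=P$, choose the paths $P_i$ greedily, and stop. If $P$ meets fewer than $2u$ heavy paths, we delete it from $\mathcal S$.

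A deletion removes fewer than $7u$ intersecting pairs, apart from pairs with short paths that are not heavy. Each short path is in fewer than $12u$ pairs of the latter kind overall. If $\mathcal S$ became empty, there would be fewer than $12un'$ pairs. This proves the claim.

By (F1), the union of the paths $P_i$ contains $u/\lambda$ disjoint paths from their first vertices to their last vertices. These will be the rows. Their last vertices can be reached from $R_0$ through distinct paths $P'_i$ and $P_i$, hence with congestion at most $2\lambda$. By (F1) again, there are $u/(2\lambda^2)=W$ disjoint columns from $R_0$ to distinct rows.

Now apply Lemma 4.3. All terminals are entries or exits of $I$, as required. If we reversed directions, an out-comb becomes an in-comb, and a monotone core remains a monotone core. ∎

## 5 Chains

**Definition 5.1** (Chains). Let $A\subseteq I$ and $A'\subseteq I'$, where the interval $I$ lies before the interval $I'$. We say that $A$ is *linked* to $A'$ if, for any two subsets of $A$ and $A'$ of equal size, there is a flow such that

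- one unit starts at each vertex of the first subset, and one unit ends at each vertex of the second;
- all loads are at most $\kappa$;
- all inner vertices of its walks lie after $I$ and before $I'$.

A *chain* of length $L$ is a sequence of blocks $\Gamma_1,\dots,\Gamma_L$ with subsets $\mathrm{In}'_j$ and $\mathrm{Out}'_j$ of the terminals of $\Gamma_j$, each of weight at least $9/10$, such that $\mathrm{Out}'_j$ is linked to $\mathrm{In}'_{j+1}$ for all $j<L$.

**Lemma 5.2.** *Let $L\ge2$ and $B\ge\lambda$ be integers. Let $\mathcal P$ be a $\lambda^7LB$-dense family of $n\le2^\lambda$ paths with congestion at most $\lambda$. Suppose that every $(B/8)$-dense refinement of $\mathcal P$ with at most $\lambda^7Ln$ paths has a block of one of two given kinds, with $|\mathrm{In}|,|\mathrm{Out}|\le B^2/n$. Then $\mathcal P$ has a chain of $L$ such blocks, all of the same kind.*

The density assumption gives $\lambda^7Ln\le n^2$.

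*Proof.* Put $\ell=\lambda^6L$, $T=\lambda^4$, and $\varepsilon=2^{-14}$.

**Segments.** We cut the paths into *segments* by scanning the vertices in topological order. Each path has a current segment, initially empty. At a vertex $v$, we add $v$ to the current segments of the paths through $v$. We then *close* each of these segments that meets at least $B$ other segments, and start a new empty segment on its path.

We halt as soon as at least $\ell n$ segments are closed, and discard the rest of the paths. Every segment meets fewer than $B+\lambda\le2B$ others. So we do halt, since otherwise $\mathcal P$ would have fewer than $(\ell+1)nB$ intersecting pairs.

The number $m$ of segments satisfies $\ell n\le m\le2\ell n\le n^2$. At least $\ell nB/2\ge mB/4$ pairs of segments intersect.

**A random walk.** Let $\pi$ map each segment to the next one on its path, and the last segment of a path to the first. Let $\Pi$ be the symmetric stochastic matrix with entry $1/(4B)$ for distinct intersecting segments and entry $0$ for other distinct segments. Its diagonal entries are at least $1/2$.

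Consider the stationary process $\dots,x_0,y_0,x_1,y_1,\dots$ with uniform marginals, in which $y_i$ is drawn from $\Pi(x_i,\cdot)$ and $x_{i+1}=\pi(y_i)$. Its time reversal has the same form, with $\pi^{-1}$ in place of $\pi$. The step from $y_i$ to $x_{i+1}$ is *legal* unless $y_i$ is the last segment of its path. Each step is illegal with probability $n/m\le1/\ell$.

A trajectory $y_i,x_{i+1},\dots,x_j$ with only legal steps gives a walk from any vertex of $y_i$ to any vertex of $x_j$. The walk follows the paths of $\mathcal P$, and it *switches* at a common vertex of $x_h$ and $y_h$ whenever these segments differ.

Given $y_0=\sigma$, let $F_\sigma$ be the law of the variable that equals $y_T$ if all steps up to $y_T$ are legal, and equals a special symbol otherwise. Given $x_0=\sigma$, define $G_\sigma$ in the same way from $x_{-T}$. Writing $\|\cdot\|$ for total variation distance, put
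$$d(\sigma,\sigma')=\|F_\sigma-F_{\sigma'}\|+\|G_\sigma-G_{\sigma'}\|.$$
We claim that
$$\mathbb E\,d(x_0,y_0)=O(\lambda^{-3/2}).\tag{1}$$

Let $h_t$ be the conditional entropy of $y_t$ given $y_0$. Since $x_0$ and $y_{-1}$ determine each other, the conditional mutual information $I(y_0;y_t\mid x_0)$ equals $h_{t+1}-h_t$. By the data processing inequality it does not increase with $t$. As $h_t\le\log m$, its value at $t=T$ is at most $(\log m)/T=O(\lambda^{-3})$.

Let $F^0_\sigma$ be the law of $y_T$ given $y_0=\sigma$, and $\bar F_\sigma$ its law given $x_0=\sigma$. Pinsker's inequality gives $\mathbb E\|F^0_{y_0}-\bar F_{x_0}\|=O(\lambda^{-3/2})$. Since the diagonal of $\Pi$ is at least $1/2$, the same estimate holds for $\mathbb E\|F^0_{x_0}-\bar F_{x_0}\|$. It therefore holds for $\mathbb E\|F^0_{x_0}-F^0_{y_0}\|$. Passing from $F^0$ to $F$ adds at most $2T/\ell\le2\lambda^{-2}$. The argument for $G$ is symmetric, and (1) follows.

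**Clusters.** By (1) and Proposition 3.2, the segments have a partition into sets of diameter at most $\varepsilon$ that separates $x_0$ from $y_0$ with probability at most $1/100$. This partition separates at most $mB/50$ intersecting pairs.

A *cluster* is a part $K$ that contains at least $|K|B/8$ intersecting pairs, so $|K|\ge B/4$. The clusters contain at least $(\frac14-\frac18-\frac1{50})mB\ge mB/10$ intersecting pairs. Hence they contain at least $m/10$ segments.

The nonempty segments of a cluster $K$ form a $(B/8)$-dense refinement of $\mathcal P$. Fix a block $\Gamma(K)$ for it. For each terminal $a$, fix a segment $\sigma_a\in K$ witnessing that $a$ is an entry or an exit, respectively.

We build a digraph on the clusters, starting with no arcs. An arc from $K$ to $K'$ records that their blocks have the same kind, and that out-terminals of $\Gamma(K)$ of weight at least $9/10$ are linked to in-terminals of $\Gamma(K')$ of weight at least $9/10$. Such a digraph is acyclic. It suffices to show that we can add a new arc whenever there is no path on $L$ vertices.

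If there is no such path, color each cluster by the kind of its block and the length of a longest path ending at it. This uses at most $2L$ colors, and no arc is monochromatic. Give each cluster with more than $m/(2L)$ segments its own color, and split the remaining color classes greedily. We obtain at most $4L$ colors, and each color class is a single cluster or has at most $m/L$ segments.

**Choosing two clusters.** Let $R=320L$, and consider the $R$ times $2T+1,\,2(2T+1),\dots,R(2T+1)$. Such a time $i$ is a *visit* to a cluster $K$ if $x_i=y_i\in K$. A *passage* is a pair $(i,j)$ such that $i$ is a visit, $j$ is the next visit to a cluster of the same color, and all steps between them are legal.

The expected number of visits is at least $R/20$. At most $4L=R/80$ visits are the last of their color. With probability at least $1-R(2T+1)/\ell\ge79/80$, all relevant steps are legal. So the expected number of passages is at least $R/40$. Let $p(K,K')$ be the expected number of passages from $K$ to $K'$, divided by $R$. Then
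$$\sum_{K,K'}p(K,K')\ge\tfrac1{40}.$$

Consider a passage $(i,j)$ from $K$ to $K'$, an out-terminal $a$ of $\Gamma(K)$, and an in-terminal $b$ of $\Gamma(K')$. Define
$$\alpha_a=\min\Big\{1,\frac{F_{\sigma_a}(y_{i+T})}{F_{y_i}(y_{i+T})}\Big\},\qquad \beta_b=\min\Big\{1,\frac{G_{\sigma_b}(x_{j-T})}{G_{x_j}(x_{j-T})}\Big\}.$$
The *loss* of $a$ for $(K,K')$ is the expected sum of $1-\alpha_a$ over these passages, divided by $R$. The loss of $b$ is defined from $1-\beta_b$ in the same way. The loss of $(K,K')$ is the sum of all these losses, each multiplied by the weight of its terminal.

Conditional on a visit to $K$ at time $i$ and on $y_i$, the expected contribution of that visit to the losses of $a$ is at most $\|F_{y_i}-F_{\sigma_a}\|/R\le\varepsilon/R$. The symmetric statement holds for $b$. Hence the losses of all pairs $(K,K')$ sum to at most $2\varepsilon$.

The pairs whose loss exceeds $320\varepsilon\,p(K,K')$ thus contribute at most $1/160$ to $\sum p(K,K')$. Let $S$ be the number of segments in the color class of $K$. The monochromatic pairs with $p(K,K')<|K||K'|/(160mS)$ also contribute at most $1/160$.

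Fix a monochromatic pair $(K,K')$ of neither type, and write $p=p(K,K')$. Then
$$\frac{2|K|}{pm},\ \frac{2|K'|}{pm}\ \le\ 320\max\Big\{1,\frac{4m}{LB}\Big\}\ \le\ \Phi:=\frac{2560\,\lambda^6n}{B}.\tag{2}$$
Call a terminal *good* if its loss is at most $p/4$. On each side, the good terminals have weight at least $1-1280\varepsilon\ge9/10$. It remains to show that they are linked.

**The flow.** Let $a$ and $b$ be good. Weight each passage from $K$ to $K'$ by $\alpha_a\beta_b/R$ times its probability. The total weight is at least $p/2$. Draw a passage $(i,j)$ in proportion to these weights.

Replace the part from $y_i$ to $y_{i+T}$ by a trajectory that starts at $\sigma_a$, conditioned to be legal and to end at the same segment. Replace the part from $x_{j-T}$ to $x_j$ symmetrically, so that it ends at $\sigma_b$. This gives a random $a$–$b$ walk, that is, a flow of value one. The walk leaves the interval of $\Gamma(K)$ with its first arc, and enters that of $\Gamma(K')$ with its last arc. Since $H$ is acyclic, its inner vertices lie between the two intervals.

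We bound the expected number of occurrences of a fixed segment $\sigma$. In any outcome of the process, the middle parts of different passages from $K$ to $K'$ do not overlap in time. By stationarity and (2), the middle part therefore contributes at most
$$\frac2{pR}\cdot\frac{2R(2T+1)}m\le\frac{6T\Phi}{|K|}\le\frac{24T\Phi}B.$$

By the choice of $\alpha_a$, the probability that $y_{i+T}=z$ is at most $\frac2p\cdot\frac{|K|}m F_{\sigma_a}(z)\le\Phi F_{\sigma_a}(z)$. So the law of the first part is at most $\Phi$ times that of the unconditioned process started at $\sigma_a$.

In that process, the probability that the first switch occurs at a given step and leads to a given segment is at most $1/(4B)$. Later steps are doubly stochastic and preserve this bound. Thus the occurrences of $\sigma$ after the first switch contribute at most $T^2\Phi/B$. Before the first switch, the walk stays on the path of $\mathcal P$ containing $\sigma_a$. The last part is symmetric.

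Finally, take two sets of good terminals of equal size, match them arbitrarily, and add up the flows. There are at most $B^2/n$ of them. Distinct terminals on the same side use distinct paths of $\mathcal P$, and each vertex lies on at most $\lambda$ segments. So every load is at most
$$2\lambda+\lambda\cdot\frac{B^2}n\cdot\frac{(2T^2+24T)\Phi}B=O(\lambda^{15})\le\kappa.$$
We may add the arc from $K$ to $K'$. It is new because it is monochromatic. ∎

Our first application of Lemma 5.2 turns combs into a router.

**Lemma 5.3.** *Let $k\ge1$. Let $\mathcal P$ be a $\lambda^{157}k^4$-dense family of $n\le\min\{\lambda^{181}k^5,2^{\lambda/2}\}$ paths with congestion at most $\lambda$. Then $\mathcal P$ has a block that is a router of order $\lambda^{22}k$ or a monotone core of order $\lambda^{22}k^2$.*

*Proof.* Assume that there is no such monotone core. Put
$$t=\lambda^{22}k,\qquad g=\kappa t=\lambda^{38}k,\qquad M=4g,\qquad L=g+1,\qquad B=\lambda^{111}k^3.$$
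Then $\lambda^7LB\le\lambda^{157}k^4$, $B/8\ge\lambda^4M\lambda^{22}k^2$, and $B^2/n\ge\lambda^{41}k\ge M+1$. By Lemmas 4.4 and 5.2 there is a chain $\Gamma_1,\dots,\Gamma_L$ of combs of order $M$. By symmetry, assume that they are out-combs.

The root of $\Gamma_j$ has weight $1/2$, so it belongs to $\mathrm{In}'_j$. At least $M-M/5-M/10\ge2g$ strands of $\Gamma_j$ run from $\mathrm{In}'_j$ to $\mathrm{Out}'_j$.

Start $2g$ units of flow on distinct such strands of $\Gamma_1$, and send them along the chain. In each later comb, one unit ends at the root and the others use distinct such strands. All loads are at most $\kappa$. By (F1), we obtain $2t$ disjoint paths from $\mathrm{In}'_1$. Of these, $P_1,\dots,P_t$ end at roots and $P'_1,\dots,P'_t$ end in $\mathrm{Out}'_L$.

Inside the interval of a comb, these paths use only the root and entire strands. Each $P'_j$ uses a strand of every comb. To route from the start of $P_i$ to the end of $P'_j$, follow $P_i$, then the tooth from its root to $P'_j$, and then $P'_j$. Associate with the start of $P_i$ the vertices of $P_i$ and the inner vertices of the teeth at its root. Associate with the end of $P'_j$ the vertices of $P'_j$. These sets are disjoint, so we have a router of order $t$. It is a block for the smallest interval containing the intervals of the chain. ∎

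## 6 Closing the cycles

In this section $X$ is a feedback vertex set of a digraph $D$, and $\mathcal C$ is a family of $N\le2^{\lambda/8}$ cycles whose union is $D$. We assume that $\mathcal C$ has congestion at most $\lambda$, and that each of its cycles has at most $\lambda$ vertices in $X$. Let $H=D-X$. Let $\mathcal P$ be the family of at most $\lambda N$ paths obtained by deleting $X$ from the cycles.

For $\mathcal A\subseteq\mathcal C$, let $\mathcal A^+$ be the family of cycles of $\mathcal C$ that meet a member of $\mathcal A$. We say that a nonempty $\mathcal A$ *splits* $\mathcal C$ if $|\mathcal A^+|\le\min\{4|\mathcal A|,3N/4\}$.

**Lemma 6.1.** *Let $N\ge\lambda^{21}k^2$. Suppose that $\mathcal P$ has a chain of $\lambda^3$ routers of order $\lambda^{22}k$, or a chain of $\lambda^3$ monotone cores of order $\lambda^{22}k^2$. Then $D$ has $k$ disjoint cycles, or some subfamily splits $\mathcal C$.*

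*Proof.* Let $t=k$ for routers and $t=k^2$ for monotone cores. Put $L=\lambda^3$ and $r=8\kappa t$. Shrink each core $\Gamma_j$ to order $\lceil\frac9{10}\lambda^{22}t\rceil$, keeping only terminals in $\mathrm{In}'_j\cup\mathrm{Out}'_j$. Initially all its terminals and labels are *live*. A route is live if its terminals and label are live. Let $U_j$ be the set of vertices on live routes of $\Gamma_j$.

For $1<j<L$ we maintain a family $\mathcal J_j$ of disjoint paths in $D-U_j$, initially empty. Suppose that $D-U_j$ has more than $|\mathcal J_j|$ disjoint paths from $\bigcup_{i>j}U_i$ to $\bigcup_{i<j}U_i$. Add the current ends of $\mathcal J_j$ to these two sets and apply (F2). This enlarges $\mathcal J_j$ by one path, with exactly one new first vertex and one new last vertex.

For each of the two new ends, *reserve* a live route through it, and declare its terminals and label no longer live. The sets $U_i$ only shrink, so all families remain valid. Continue until some $\mathcal J_j$ has $r$ paths or none can be enlarged. At most $2rL$ routes are reserved, so the live part of every core has order at least $\lambda^{22}t/2$.

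*Case 1: some $\mathcal J_j$ has $r$ paths.* Send one unit of flow from each of $r$ live out-terminals of $\Gamma_j$ forward along the chain, to the first vertices of $\mathcal J_j$. A unit reaches its destination along the route reserved for it. The units that pass through a core use live routes with distinct terminals and labels.

Continue the flow along $\mathcal J_j$. Then send it in the same manner through the earlier cores to $r$ live in-terminals of $\Gamma_j$. All loads are at most $2\kappa$, and the walks meet $U_j$ only in their ends. By (F1) there are $4t$ disjoint *return paths* from live out-terminals to live in-terminals of $\Gamma_j$, meeting $U_j$ only in their ends.

If $\Gamma_j$ is a router, we close each return path by a live route and obtain $4k$ disjoint cycles.

Suppose that $\Gamma_j$ is monotone. By the Erdős–Szekeres theorem [7], some $2k$ of the $4k^2$ return paths all preserve or all reverse the order of the terminals. A set of fewer than $2k$ vertices misses $S_a$ for one of their in-terminals $a$, misses $S_b$ for one of their out-terminals $b$, and misses $Q_c$ for a live label $c$. By Menger's theorem, the union of the live routes has $2k$ disjoint paths between these terminals.

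These paths preserve the order. Together with the $2k$ return paths they form disjoint cycles, each using at most two return paths. So there are at least $k$ cycles.

*Case 2: no family can be enlarged, and all have fewer than $r$ paths.* By Menger's theorem there is a set $Z$ of at most $rL$ vertices such that, for every $1<j<L$,
$$D-U_j-Z\ \text{ has no path from }\ \textstyle\bigcup_{i>j}U_i\ \text{ to }\ \bigcup_{i<j}U_i.\tag{3}$$
Let $\mathcal Z$ be the family of cycles of $\mathcal C$ that meet $Z$. Then $|\mathcal Z|\le\lambda rL=8\lambda^{20}t\le N/4$.

The live out-terminals of $\Gamma_L$ are witnessed by distinct paths of $\mathcal P$. So at least $\lambda^{21}t/2$ cycles contain one of them. Let $\mathcal A_0$ consist of those outside $\mathcal Z$, and note that $|\mathcal A_0|>|\mathcal Z|$. Define $\mathcal A_{i+1}=\mathcal A_i^+\setminus\mathcal Z$. Unless $\mathcal A_i$ splits $\mathcal C$, we have $|\mathcal A_{i+1}|\ge3|\mathcal A_i|$ or $|\mathcal A_{i+1}|>N/2$. We may thus assume that $|\mathcal A_i|>N/2$ for some $i\le\log N+1$.

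The same argument applies to the live in-terminals of $\Gamma_1$, and the two resulting families share a cycle. Hence there is a walk from $U_L$ to $U_1$ that avoids $Z$ and consists of at most $2\log N+3\le\lambda$ subpaths of cycles of $\mathcal C$. It visits $X$ at most $\lambda^2$ times.

List the indices $i$ of the sets $U_i$ in the order in which the walk visits them. The index can decrease between two consecutive visits only if the walk passes through $X$. It falls by $L-1>\lambda^2$ in total, so it falls by at least two between some two consecutive visits. This contradicts (3). ∎

**Theorem 6.2.** *Under the assumptions of this section, $D$ has at least $(N/\lambda^{170})^{1/5}$ disjoint cycles.*

*Proof.* We use induction on $N$, with $\lambda$ fixed. Let $k=\lceil(N/\lambda^{170})^{1/5}\rceil$. The case $k\le1$ is trivial. Otherwise
$$\lambda^{170}k^5/32\le N\le\lambda^{170}k^5.$$

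We may assume that $\mathcal C$ has no $k$ disjoint members. By Turán's theorem, at least $N^2/(2k)-N/2$ pairs of its cycles intersect. At most $\lambda^2N/2$ pairs meet in $X$. So at least $N^2/(4k)$ pairs of paths of $\mathcal P$ intersect, and $\mathcal P$ is $\lambda^{168}k^4$-dense.

We apply Lemma 5.2 with $L=\lambda^3$ and $B=\lambda^{158}k^4$. Here $n=|\mathcal P|\le\lambda N\le N^2$. The refinements to be considered are $\lambda^{157}k^4$-dense, and each has at most $\min\{\lambda^{181}k^5,N^4\}$ paths. Since $N^4\le2^{\lambda/2}$, Lemma 5.3 gives a router or a monotone core in each of them. Their orders are at most $\lambda^{22}k^2\le B^2/n$. We obtain a chain as required by Lemma 6.1.

It remains to treat the case that some $\mathcal A$ splits $\mathcal C$. Put $x=|\mathcal A^+|/N\le3/4$. The families $\mathcal A$ and $\mathcal C\setminus\mathcal A^+$ are smaller than $\mathcal C$ and have disjoint unions. By induction, they yield at least
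$$\big((x/4)^{1/5}+(1-x)^{1/5}\big)(N/\lambda^{170})^{1/5}$$
disjoint cycles. The first factor is concave in $x$ and is at least one at $x=0$ and at $x=3/4$. So it is at least one in between. ∎

**Finding the cycles in polynomial time.** When $k\ge2$, all parameters above are polynomially bounded in $N$. We check that each step takes time polynomial in $N$ and the size of $D$.

- Turán's bound is achieved by the greedy algorithm.
- Lemma 4.3 uses a sweep and tests for two disjoint paths in an acyclic digraph, which take polynomial time [9].
- In Lemma 5.2, the laws $F_\sigma$ and $G_\sigma$, the numbers $p(K,K')$, and the losses are computed exactly by dynamic programming over polynomially many steps of a chain with $m$ states. At most $m^2$ arcs are added, and blocks are needed only for the clusters.
- In Lemma 5.3, we stop as soon as one cluster yields a monotone core.
- In Case 2 of Lemma 6.1, one of the two breadth-first searches finds a splitting subfamily.

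All other steps are greedy choices or maximum flow computations. The recursion in Theorem 6.2 is on disjoint nonempty subfamilies, so it makes $O(N)$ calls.

## 7 The Erdős–Pósa bound and applications

### 7.1 Proof of the main theorem

Proposition 3.1 and Theorem 6.2 already give Theorem 1.1 with $\log n$ in place of $\log k$. To remove the dependence on $n$, we embed an expander on a well-linked set, as in [5].

*Proof of Theorem 1.1.* Let $D_0$ be a digraph with $\tau(D_0)\ge2$. Put $\lambda=\lceil C\log^7\tau(D_0)\rceil$ for a large constant $C$. It suffices to prove that $\tau(D)\le\lambda^{171}\nu(D)^5$ for every induced subgraph $D$ of $D_0$. Let $D$ be a smallest counterexample, and write $\tau=\tau(D)$ and $\nu=\nu(D)$.

Let $\mathcal B$ be the family of strongly connected subgraphs of $D$ that have more than $\nu/2$ disjoint cycles. Any two of them intersect. Let $Y$ be a smallest set meeting all of them, so $|Y|\le\tau$. The strong components $D_i$ of $D-Y$ satisfy $\nu(D_i)\le\nu/2$ and $\sum_i\nu(D_i)\le\nu$. By minimality of $D$,
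$$\tau\le|Y|+\lambda^{171}\sum_i\nu(D_i)^5\le|Y|+\lambda^{171}\nu^5/16\le|Y|+\tau/16.$$

We recall Reed's argument [22] that any disjoint sets $A,A'\subseteq Y$ of equal size are joined by $|A|$ disjoint $A$–$A'$ paths. Suppose that a set $Z$ with $|Z|<|A|$ meets all such paths. The set $(Y\setminus A)\cup Z$ is smaller than $Y$, so some member of $\mathcal B$ avoids it. That member avoids $Z$ and meets $A$. Likewise, some member avoids $Z$ and meets $A'$. Their union is strongly connected, a contradiction.

Delete a vertex from $Y$, if necessary, to make $|Y|$ even. Then $\tau/2\le|Y|\le\tau$. For each partition of $Y$ into halves, fix $|Y|/2$ disjoint paths in each of the two directions. Apply Proposition 3.3 to the matchings given by one direction, obtaining $\Delta=O(\log^2\tau)$ partitions.

Let $E$ be the multidigraph on $Y$ with an arc for each path fixed for these partitions. All its in-degrees and out-degrees equal $\Delta$. Thus equally many arcs enter and leave any set, and at least $|Y|/8$ arcs leave any set of $|Y|/2$ vertices.

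Given a feedback vertex set of $E$, order $Y$ so that every backward arc has an end in this set. The arcs leaving the second half of the order show that $\tau(E)\ge|Y|/(16\Delta)$.

By Proposition 3.1, $E$ has a family of $N'=\Omega(\tau/\log^4\tau)$ cycles with congestion $O(\log\tau)$, where $N'\le\tau$. Each gives a closed walk of $D$, in which we choose a cycle. The resulting family has congestion $O(\Delta\log\tau)=O(\log^3\tau)$.

Let $X$ be a minimum feedback vertex set of $D$. On average, a cycle of the family has $O(\log^7\tau)$ vertices in $X$. So $N\ge N'/2\ge\tau/\lambda$ of the cycles have at most $\lambda$ vertices in $X$. Theorem 6.2, applied to their union, gives $\nu^5\ge N/\lambda^{170}\ge\tau/\lambda^{171}$. This is a contradiction. ∎

### 7.2 Approximating cycle packings

*Proof of Theorem 1.2.* Write $\nu^*=\nu^*(D)\ge\nu(D)$, and assume that $D$ has a cycle. Take the feedback vertex set $X$ and the family of cycles from Proposition 3.1. At least half of these cycles have $O(\log^3n)$ vertices in $X$. The algorithm of Theorem 6.2, with $\lambda=O(\log^3n)$, finds at least $(\nu^*)^{1/5}/\log^{O(1)}n$ disjoint cycles. This proves the first statement. It also proves the second when $\nu^*\le n^{5/9}$.

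Otherwise, repeatedly take a shortest cycle and delete its vertices. While fewer than $\nu^*/2$ vertices have been deleted, a fractional packing of value at least $\nu^*/2$ remains. So some remaining cycle has at most $2n/\nu^*$ vertices. We thus find at least $(\nu^*)^2/(4n)\ge\nu^*/(4n^{4/9})$ disjoint cycles. ∎
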